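# Homotopy equivalent toric threefolds that are not homeomorphic, and non-rigidity of moment-angle manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct two smooth projective toric threefolds that are homotopy equivalent but not homeomorphic. This settles the cohomological rigidity problem in its last open dimension. It also gives negative answers to the questions of Masuda and Suh on homotopy equivalence and on Pontryagin classes. In every complex dimension at least four, we find one homotopy type containing infinitely many pairwise non-homeomorphic projective toric manifolds. Finally, we show that cohomological rigidity fails for moment-angle manifolds, even in its bigraded form.

## 1. Introduction

A *toric manifold* is a smooth complete complex toric variety. Cohomology is integral unless stated otherwise. Masuda and Suh [MS, Problems 1 and 5] asked:

1. Are toric manifolds with isomorphic cohomology rings homeomorphic?
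2. Are homotopy equivalent toric manifolds homeomorphic?
3. If two toric manifolds have isomorphic cohomology rings, does some isomorphism preserve their Pontryagin classes?

Fan, Ma and Wang [FMW] study the first question together with a companion problem:

4. Are moment-angle manifolds with isomorphic graded, or bigraded, cohomology rings homeomorphic?

**Previous results.** Question 1 has a positive answer in complex dimension at most two [MS], for Bott manifolds [CHJ], over Pogorelov polytopes [BEMPP], and over flag spheres satisfying the separable circuit condition [FMW].

Recently Fu, Gong, Ivanov and Li [FGIL] found counterexamples to Question 1 in every dimension at least four, leaving dimension three open. Their pairs are not homotopy equivalent, and their ring isomorphisms preserve Pontryagin classes. So their examples do not decide Questions 2 and 3.

For Question 4, [FMW] proves bigraded rigidity for flag spheres satisfying the separable circuit condition. Choi [Ch] showed that bigraded Betti numbers alone do not suffice. I know of no earlier counterexample to Question 2, 3 or 4.

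**New results.**

**Theorem A.** *There are homotopy equivalent smooth projective toric threefolds $X$ and $X'$ such that no graded ring isomorphism $H^*(X)\to H^*(X')$ carries $p_1(X)$ to $p_1(X')$. In particular, $X$ and $X'$ are not homeomorphic.*

The last assertion follows from Novikov's topological invariance of rational Pontryagin classes. Thus Questions 1–3 all have negative answers in the least possible dimension. The same examples work for quasitoric and topological toric 6-manifolds.

In higher dimensions, rigidity fails even up to finite ambiguity.

**Theorem B.** *For every $n\ge4$ there are infinitely many smooth projective toric $n$-folds that are all homotopy equivalent and pairwise non-homeomorphic.*

**Theorem C.** *There are simplicial polytopes with boundary complexes $K$ and $K'$ such that the moment-angle manifolds $\mathcal Z_K$ and $\mathcal Z_{K'}$ have isomorphic bigraded integral cohomology rings but are not homotopy equivalent, even stably.*

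For Theorems A and B we use a toric orbifold whose cubic intersection form has an infinite group of integral automorphisms, only the identity of which preserves $p_1$. One automorphism exchanges two isomorphic singular points, at the level of local class groups. We resolve these points in two different ways, and then exchange the resolutions.

Theorem C is independent of the other two. It uses two bistellar flips whose effects on cohomology are additive, but whose effects on the rank of $Sq^2$ are not.

We do not decide whether toric threefolds with isomorphic cohomology rings must be homotopy equivalent.

## 2. A toric orbifold

We use the following standard facts [CLS, BP] about a projective simplicial toric variety $Y$.

- The ring $H^*(Y;\mathbb Q)$ is the symmetric algebra on $\operatorname{Cl}(Y)\otimes\mathbb Q$ modulo the Stanley–Reisner relations.
- If a maximal cone $\tau$ has multiplicity $d$, the product of its divisors is $1/d$. The class group of its affine chart $U_\tau$ has order $d$. It is the quotient of $\operatorname{Cl}(Y)$ by the divisors of the rays outside $\tau$.
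- If $Y$ is smooth, it is simply connected and has the homotopy type of a complex with only even cells. Its cohomology is generated by $H^2(Y)=\operatorname{Cl}(Y)$, and $p_1(Y)$ is the sum of the squares of the invariant prime divisors.

### The fan

Consider the vectors
$$
\begin{aligned}
a_0&=(1,0,0),& b_0&=(0,0,1),& c_0&=(-1,-3,-7),\\
a_1&=(0,1,0),& b_1&=(2,22,7),& c_1&=(1,19,7).
\end{aligned}
$$
Let $\Lambda$ be the group generated by corresponding symbols $A_i,B_j,C_k$, modulo the three linear relations given by the coordinates. It is free on
$$u=C_0-C_1-B_1,\qquad v=B_1,\qquad w=C_0,$$
and
$$A_0=u-v,\quad A_1=19u-3v-16w,\quad B_0=7u,\quad C_1=w-u-v.$$
Put $\sigma_{ijk}=\operatorname{cone}(a_i,b_j,c_k)$ and $H=13u-2v+w$. Direct calculation gives the following table.

| $ijk$ | multiplicity | identity in $\Lambda$ |
|---|---|---|
| 000 | 3 | $3H=14A_1+263v+227C_1$ |
| 001 | 19 | $19H=13A_1+v+227C_0$ |
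| 010 | 133 | $19H=A_1+263u+35C_1$ |
| 011 | 21 | $3H=2A_1+u+35C_0$ |
| 100 | 1 | $H=14A_0+13v+C_1$ |
| 101 | 1 | $H=13A_0+11v+C_0$ |
| 110 | 7 | $H=A_0+13u+C_1$ |
| 111 | 7 | $H=2A_0+11u+C_0$ |

Row $ijk$ expresses $H$ as a positive combination of $A_{1-i},B_{1-j},C_{1-k}$. So it gives a simple vertex of the three-dimensional polyhedron of all nonnegative real expressions of $H$ in the six classes. The three edges at this vertex end at the vertices whose labels differ from $ijk$ in one place. Since the graph of a polyhedron is connected, the polyhedron is a combinatorial cube. Its normal fan has the maximal cones $\sigma_{ijk}$.

Let $Y$ be the resulting projective toric threefold. Then $\operatorname{Cl}(Y)=\Lambda$, and $H$ is an ample rational class. For each of the twelve two-dimensional cones, the $2\times2$ minors of the generators have greatest common divisor $1$. So $Y$ has isolated singularities.

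Write $\sigma=\sigma_{110}$ and $\bar\sigma=\sigma_{111}$. Their local class groups are identified with $\mathbb Z/7$ by the maps $\chi,\bar\chi:\Lambda\to\mathbb Z/7$ given by
$$\chi(u,v,w)=(1,1,2),\qquad \bar\chi(u,v,w)=(1,1,0).$$
These satisfy
$$\chi(A_1,B_1,C_0)=\bar\chi(C_1,B_1,A_1)=(5,1,2).\tag{1}$$

Let $\theta$ be the linear map sending $(a_1,b_1,c_0)$ to $(c_1,b_1,a_1)$. It sends
$$\nu=\tfrac17(5a_1+b_1+2c_0)=(0,3,-1)$$
to $(1,17,6)$. Both cones have multiplicity $7$, so $\theta\in GL_3(\mathbb Z)$. It induces an isomorphism $U_\sigma\cong U_{\bar\sigma}$, which by (1) respects our identifications of their class groups with $\mathbb Z/7$.

### Intersection numbers

Put
$$s=u+v,\qquad \alpha=u-w,\qquad \beta=w-v,\qquad \gamma=\alpha+\beta=u-v.$$
Then $s,\alpha,\beta$ is a basis of $V=\Lambda\otimes\mathbb Q$, and
$$
\begin{gathered}
A_0=\gamma,\qquad B_0=\tfrac72(s+\gamma),\qquad C_0=\tfrac12(\beta-\alpha+s),\\
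A_1=19\alpha+3\beta,\qquad B_1=\tfrac12(s-\gamma),\qquad C_1=\tfrac12(\beta-\alpha-s).
\end{gathered}
$$
With $\kappa=\alpha^2/3$, the relations $A_0A_1=B_0B_1=C_0C_1=0$ give
$$\alpha\beta=0,\qquad \beta^2=-19\kappa,\qquad s^2=-16\kappa .$$
Hence $\kappa\alpha=\kappa\beta=0$. The equation $A_1B_0C_0=1$ gives $\kappa s=-2/399$.

On the plane $\Pi=\mathbb Q\alpha+\mathbb Q\beta$, let $q(x\alpha+y\beta)=3x^2-19y^2$, with associated bilinear form $\langle\ ,\ \rangle$. For $\xi=zs+x\alpha+y\beta$ we obtain
$$\xi^3=\tfrac{2}{399}\,z\,\bigl(16z^2-3q(x\alpha+y\beta)\bigr).\tag{2}$$
Let $P$ be the sum of the squares of the six divisors. Then $P=480\kappa+24s\gamma$, so
$$P\xi=-\tfrac{48}{399}\,(20z+3x-19y).\tag{3}$$
The expression in parentheses takes the values $2,18,-1$ on $u,v,w$. It is therefore integral on $\Lambda$.

**Lemma 1.** *An automorphism $h$ of $\Lambda$ preserving both (2) and (3) is the identity.*

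*Proof.* The form (2) is the product of $z$ and a nondegenerate ternary quadratic form. By unique factorization, $h$ preserves the plane $\Pi$ and its orthogonal line $\mathbb Qs$. Since $s^3\ne0$, we have $hs=s$. Hence $h|_\Pi$ preserves $q$.

On $\Pi$, the form (3) is a nonzero multiple of $\langle\gamma,\cdot\rangle$, so $h\gamma=\gamma$. As $q(\gamma)=-16\neq0$, the only nonidentity possibility is the reflection of $\Pi$ fixing $\gamma$. That reflection sends $\alpha$ to $-\alpha-\frac38\gamma\notin\Lambda$. ∎

**Lemma 2.** *There is an involution $g$ of $\Lambda$ preserving (2) such that:*

(a) $P\,g\xi-P\xi\in48\mathbb Z$ *for all* $\xi\in\Lambda$;

(b) $\bar\chi\circ g=\chi$ *and* $\chi\circ g=\bar\chi$;

(c) $g\xi$ *and* $\xi$ *have the same image in* $\operatorname{Cl}(U_\tau)$ *for every maximal cone* $\tau\ne\sigma,\bar\sigma$.

*Proof.* Set
$$f=-38\alpha+15\beta,\qquad \ell(\xi)=4x+10y,\qquad g\xi=\xi+\ell(\xi)f.$$
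We have $q(f)=57$ and $\langle x\alpha+y\beta,f\rangle=-57(2x+5y)$. So $g$ fixes $s$ and acts on $\Pi$ as the orthogonal reflection negating $f$. It therefore preserves (2). It preserves $\Lambda$ because $\ell(u,v,w)=(7,-7,3)$.

Formula (3) gives $Pf=48$, which proves (a).

Since $f=-38u-15v+53w$, we have $\bar\chi(f)=3$. Thus $\bar\chi\circ g=\bar\chi+3\ell=\chi$, which proves (b).

For (c), we must show that $f$ vanishes in the class group of each cone $\sigma_{0jk}$. Modulo $A_1$ we have $f\equiv21\beta\equiv-133\alpha$. The four cases now follow from
$$\beta=C_0-B_1,\quad 21\beta=3B_0+21C_1,\quad \alpha=-B_1-C_1,\quad 133\alpha=19B_0-133C_0.\qquad∎$$

## 3. Proof of Theorem A

### Resolutions of $Y$

A three-dimensional simplicial cone with smooth proper faces can be made smooth by successive star subdivisions at lattice points in its interior [CLS, Theorem 11.1.9]. Call such a subdivision *good*. A choice of good subdivision for each maximal cone of $Y$ gives a *good resolution* $\pi:X\to Y$. The variety $X$ is smooth, projective and toric.

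Let $X_\tau=\pi^{-1}(U_\tau)$, and let $E_\tau$ be the rational span of the exceptional divisors in $X_\tau$. Identify $V$ with $\pi^*V$. Then
$$H^2(X;\mathbb Q)=V\oplus E,\qquad E=\bigoplus_\tau E_\tau.\tag{4}$$
Products between different summands vanish, because the divisors spanning $E_\tau$ map to the fixed point of $\tau$. We call any direct sum decomposition with this property a *splitting*.

The kernel of $\operatorname{Cl}(X)\to\Lambda$ is free on the exceptional divisors. So is the kernel of $\prod_\tau\operatorname{Cl}(X_\tau)\to\prod_\tau\operatorname{Cl}(U_\tau)$. Both maps are onto. Pushforward and restriction therefore identify
$$H^2(X)=\Bigl\{(\xi,(d_\tau))\in\Lambda\times\prod_\tau\operatorname{Cl}(X_\tau):\ \xi\text{ and }d_\tau\text{ agree in }\operatorname{Cl}(U_\tau)\Bigr\}.\tag{5}$$

The components in (4) of a class $D=(\xi,(d_\tau))$ are $\xi$ and the images $e_\tau$ of $d_\tau$ in $\operatorname{Cl}(X_\tau)\otimes\mathbb Q=E_\tau$. Let $p_\tau$ be the sum of the squares of the $E_\tau$-components of the invariant divisors. Then
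$$D^3=\xi^3+\sum_\tau e_\tau^3,\qquad p_1(X)D=P\xi+\sum_\tau p_\tau e_\tau.\tag{6}$$
The terms indexed by $\tau$ are intersection numbers of compact divisors in $X_\tau$. They depend only on the toric variety $X_\tau$ and on $d_\tau$.

The next lemma is the classical uniqueness of decompositions of cubic forms (see [Ha]).

**Lemma 3.** *If $H^2(X;\mathbb Q)=U\oplus U'=\bigoplus_i W_i$ are two splittings, then $U=\bigoplus_i(U\cap W_i)$.*

*Proof.* Take $x\in U$, $y\in U'$ and any $z\in H^2(X;\mathbb Q)$. Denote $W_i$-components by subscripts. Then $x_iyz=x_iyz_i=xyz_i=0$. Thus the $U'$-component of $x_i$ has zero product with every pair of degree-two classes. It vanishes by Poincaré duality. ∎

**Proposition 4.** *Let $X$ and $X'$ be good resolutions of $Y$. An isomorphism $h:H^2(X)\to H^2(X')$ preserving the cubic form and the linear form $p_1$ restricts to the identity on $V$.*

*Proof.* For a nonzero $\xi=zs+x\alpha+y\beta$, consider the bilinear form $(\zeta,\zeta')\mapsto\xi\zeta\zeta'$ on $V$. If $z\ne0$, its restriction to $\Pi$ is nondegenerate and indefinite. If $z=0$, it vanishes on $\Pi\times\Pi$ and pairs $s$ nontrivially with $\Pi$. In both cases it has rank at least two and is not definite.

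The rank bound shows that $V$ has no splitting with a one-dimensional summand. Since $\dim V=3$, it has no nontrivial splitting. By Lemma 3, $h(V)$ lies either in $V$ or in the exceptional part $E'$ of $H^2(X';\mathbb Q)$.

Let $A$ be ample on $X'$. We have $AH^2>0$ and $HE'=0$. By the Hodge index theorem, the form $(e,e')\mapsto Aee'$ is negative definite on $E'$. If $h(V)\subset E'$, the $V$-component of $h^{-1}A$ would therefore define a definite form on $V$. We have just excluded this.

So $h(V)=V$. Taking annihilators gives $h(E)=E'$. Hence $h$ preserves $\Lambda$, which is the projection of the integral lattice to $V$. Now apply (6) and Lemma 1. ∎

The following is a special case of Zhubr's homotopy classification [Z]. We include its derivation from the diffeomorphism classification.

**Lemma 5.** *Let $M,M'$ be smooth projective toric threefolds. Suppose that an isomorphism $\Phi:H^2(M)\to H^2(M')$ preserves the cubic form, and that $p_1(M')\Phi(D)\equiv p_1(M)D\pmod{48}$ for all $D$. Then $\Phi$ is induced by a homotopy equivalence.*

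*Proof.* By Poincaré duality, $\Phi$ extends to a ring isomorphism. Identify the two rings and write $p_1(M')=p_1(M)+48c$. The classes $w_2$ agree, by Wu's formula and the identity $Sq^2(xy)=x^2y+xy^2$.

We recall three facts [MM]. First, $\pi_4(G/O)=\mathbb Z$, and a generator has $p_1=\pm48$. Second, $\pi_5(G/O)=0$. Third, $\pi_6(G/O)=\mathbb Z/2$ is detected by the surgery obstruction.

The class $c$ defines a map from the 4-skeleton of $M$ to $G/O$, constant on the 2-skeleton. This map extends over the top cell, and we can choose the extension to have zero surgery obstruction. With the appropriate sign of the generator, surgery gives a smooth manifold $M''\simeq M$ with $p_1(M'')=p_1(M)+48c$.

For closed simply connected smooth 6-manifolds with torsion-free homology and $b_3=0$, every isomorphism of $H^2$ preserving the cubic form, $w_2$ and $p_1$ is induced by a diffeomorphism [W, J, Z]. Apply this to $M''$ and $M'$. ∎

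### The two threefolds

The interior of $\sigma$ contains the primitive vectors
$$\nu=\tfrac17(5a_1+b_1+2c_0),\qquad \nu'=\tfrac17(4a_1+5b_1+3c_0)=(1,15,2).$$
Star subdivision at $\nu$ gives cones of multiplicities $5,1,2$. Star subdivision at $\nu'$ gives multiplicities $4,5,3$. The multiplicity of a face divides that of a cone containing it, and both triples are pairwise coprime. So all the new two-dimensional cones are smooth. We can therefore continue to good subdivisions $S$ and $T$ of $\sigma$ that begin at $\nu$ and $\nu'$, respectively.

Fix any good subdivisions of the six cones other than $\sigma$ and $\bar\sigma$. Define

- $X$ by using $S$ on $\sigma$ and $\theta T$ on $\bar\sigma$;
- $X'$ by using $T$ on $\sigma$ and $\theta S$ on $\bar\sigma$.

**They are homotopy equivalent.** In the description (5), set
$$\Phi(\xi,d_\sigma,d_{\bar\sigma},\dots)=(g\xi,\ \theta^{-1}d_{\bar\sigma},\ \theta d_\sigma,\dots),$$
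leaving the other six components unchanged. By Lemma 2(b) and (c), this is an isomorphism $H^2(X)\to H^2(X')$. By (6) and Lemma 2, it preserves the cubic form and preserves $p_1$ modulo $48$. Lemma 5 applies.

**No ring isomorphism preserves $p_1$.** Suppose one does. After composing, if necessary, with multiplication by $(-1)^k$ on $H^{2k}$, we obtain $h:H^2(X)\to H^2(X')$ preserving both forms. By Proposition 4, $h$ is the identity on $V$, and $\pi_*h=\pi_*$.

Let $Y_1\to Y$ be the single star subdivision at $\nu$, and let $F\in H^2(X;\mathbb Q)$ be the pullback of its exceptional divisor. As in (4), there is a splitting
$$H^2(X;\mathbb Q)=V\oplus\mathbb QF\oplus\bigoplus_\tau E_\tau ,$$
where $\tau$ now ranges over the maximal cones of $Y_1$.

Let $\mu(D)$ be the coefficient of $F$ in $D$. On the divisors of the rays $a_1,b_1,c_0,\nu$, the functional $\mu$ takes the values $-\frac57,-\frac17,-\frac27,1$. It vanishes on all other invariant divisors. By (1),
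$$\mu(H^2(X))=\tfrac17\mathbb Z,\qquad 7\mu(D)\equiv-\chi(\pi_*D)\pmod 7.\tag{7}$$
The cone spanned by $a_1,b_1,\nu$ has multiplicity $2$, so $\frac57\cdot\frac17F^3=\frac12$.

Define $Y_1'$, $F'$ and $\mu'$ for $X'$ in the same way, using $\nu'$. The same calculation gives $\mu'(H^2(X'))=\frac17\mathbb Z$ and $\frac47\cdot\frac57F'^3=\frac13$. Thus
$$F^3=\tfrac{49}{10},\qquad F'^3=\tfrac{49}{60}.\tag{8}$$

By (7), every integral class $D$ on $X$ with $DF=0$ satisfies $\chi(\pi_*D)=0$. So every integral class $D$ on $X'$ with $D\cdot hF=0$ also satisfies $\chi(\pi_*D)=0$.

By Lemma 3, $hF$ lies in $\mathbb QF'$ or in $E'_\tau$ for some maximal cone $\tau$ of $Y_1'$. Suppose the latter. One of the rays $a_1,b_1,c_0$ lies outside $\tau$. Its divisor $D$ on $X'$ misses the fibre over the fixed point of $\tau$, so $D\cdot hF=0$. But $\chi(\pi_*D)\ne0$ by (1), a contradiction.

Hence $hF=\lambda F'$ for some $\lambda\in\mathbb Q$. Since $\mu(D)=DF^2/F^3$, and similarly for $\mu'$, we get $\mu'\circ h=\lambda\mu$. Both $\mu$ and $\mu'$ have image $\frac17\mathbb Z$, so $\lambda=\pm1$. This contradicts (8) and proves Theorem A. ∎

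## 4. Proof of Theorem B

Let $r$ fix $s$ and $\alpha$ and negate $\beta$. It preserves (2). It also preserves $\Lambda$, because $2y$ is integral on $\Lambda$. On $\Pi$ we have
$$gr(\alpha)=-151\alpha+60\beta,\qquad gr(\beta)=380\alpha-151\beta.$$
This map has determinant $1$ and trace $-302$, so neither eigenvalue is a root of unity. Choose a positive power $\psi$ of $gr$ that acts trivially on $\Lambda/399\Lambda$. The vectors $\psi^j\gamma$, for $j\in\mathbb Z$, are distinct.

Every local class group of $Y$ is killed by $399$. So
$$\Psi(\xi,(d_\tau))=(\psi\xi,(d_\tau))$$
is an automorphism of $H^2(X)$ preserving the cubic form. By (3) and (6), it preserves $p_1$ modulo $48$. By Lemma 5, it is induced by a homotopy self-equivalence of $X$.

The classes $L_j=399\,\psi^ju\in V$ are Cartier on $Y$, so they define line bundles on $X$. Put
$$W_j=\mathbb P(\mathcal O\oplus L_j).$$
These are smooth projective toric fourfolds. Since $\Psi L_j=L_{j+1}$, the bundle $W_{j+1}$ is the pullback of $W_j$ along a homotopy equivalence. So all the $W_j$ are homotopy equivalent. Note also that the classes
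$$L_j^2=\tfrac{399^2}{4}\bigl(-32\kappa+2s\,\psi^j\gamma\bigr)\tag{9}$$
are nonzero and distinct.

Fix $k\ge0$. Suppose that a ring isomorphism
$$\varphi:H^*(W_i\times\mathbb{CP}^k)\to H^*(W_j\times\mathbb{CP}^k)$$
preserves $p_1$. By Novikov's theorem, it suffices to prove that $i=j$. We first locate the base by factoring the top intersection form, as in [FGIL, §4].

Let $\eta$ be the first Chern class of the vertical tangent bundle of $W_j$. Then
$$H^*(W_j;\mathbb Q)=H^*(X;\mathbb Q)[\eta]/(\eta^2-L_j^2),\qquad p_1(W_j)=p_1(X)+L_j^2 .$$
For $D\in H^2(X;\mathbb Q)$, this gives
$$(D+t\eta)^4=8t\,Q_j(D,t),\qquad Q_j(D,t)=D^3+t^2L_j^2D.$$

The cubic $Q_j$ is irreducible. Indeed, on the span of $s$, $F$ and the analogue of $F$ over $\bar\sigma$, it restricts to a diagonal ternary cubic with nonzero coefficients.

Its derivative in a direction $(D_0,t_0)$ is
$$3D_0D^2+2t_0tL_j^2D+t^2L_j^2D_0 .$$
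If this vanishes identically, setting $t=0$ gives $D_0=0$, and then $t_0=0$.

The top intersection form of $W_j\times\mathbb{CP}^k$ is $Q_j$ times linear factors. Thus $H^2(\mathbb{CP}^k;\mathbb Q)$ is exactly the space of directions along which the unique irreducible cubic factor is constant. So $\varphi$ preserves this subspace. Dividing by the ideal generated by $H^2(\mathbb{CP}^k)$, we may assume $k=0$.

Now $t$ is the unique linear factor of the top intersection form. So $\varphi$ preserves $H^2(X)$, and hence the subring $H^*(X)$. Write $\varphi(\eta)=\pm\eta+D$. Its square lies in $H^*(X)$, which forces $D=0$. Therefore $\varphi(L_i^2)=L_j^2$, and consequently $\varphi(p_1(X))=p_1(X)$.

By Proposition 4, $\varphi$ acts on $V$ as $\pm1$. Thus $L_i^2=L_j^2$, and $i=j$ by (9). ∎

## 5. Proof of Theorem C

The notation of this section is independent of the previous ones. Write $K_J$ for the full subcomplex of $K$ on a vertex subset $J$, and $J^c$ for the complement of $J$.

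For any coefficient ring, the Hochster–Baskakov formula [BP, Theorem 4.5.8] gives
$$H^*(\mathcal Z_K)=\bigoplus_J\widetilde H^*(K_J).$$
The summand $\widetilde H^d(K_J)$ has bidegree $(d+1-|J|,\,2|J|)$. The product of the summands for $I$ and $J$ is zero unless $I\cap J=\emptyset$. In that case it is induced, up to sign, by the inclusion $K_{I\cup J}\to K_I*K_J$.

By [BBCG], $\Sigma\mathcal Z_K\simeq\bigvee_{J\ne\emptyset}\Sigma^{|J|+2}K_J$. So the rank of $Sq^2$ on $H^*(\mathcal Z_K;\mathbb F_2)$, which is a stable homotopy invariant, equals
$$\rho(K)=\sum_J\operatorname{rank}\bigl(Sq^2\text{ on }\widetilde H^*(K_J;\mathbb F_2)\bigr).$$

**Proposition 6.** *For some $m$ and $n$ there are four simplicial $n$-polytopes, with boundary complexes $K^{00},K^{01},K^{10},K^{11}$ on $[m]$, such that:*

(a) *every non-face has more than $\max(m/3,4)$ elements;*

(b) $\widetilde H^*(K^{00}_J)\oplus\widetilde H^*(K^{11}_J)\cong\widetilde H^*(K^{01}_J)\oplus\widetilde H^*(K^{10}_J)$ *as graded groups, for every $J$;*

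(c) $\rho(K^{00})+\rho(K^{11})\ne\rho(K^{01})+\rho(K^{10})$.

*Proof.* The ideas of encoding an arbitrary complex in a moment-angle manifold, and of producing flips by wall-crossing, come from Bosio and Meersseman [BM].

We use Gale duality in the following form [G, §5.4]. Let $f_1,\dots,f_m$ be linear forms on $\mathbb R^r$. Suppose that any $r$ of them are independent, and that at least two are positive at each nonzero point. They determine a simplicial polytope of dimension $m-r-1$ with vertex set $[m]$, with these properties:

- A set $I$ is a non-face exactly when some $\xi\ne0$ satisfies $f_j(\xi)\le0$ for all $j\notin I$.
- The facets are the complements of the $(r+1)$-sets that satisfy a linear relation with positive coefficients.

*Step 1: a model complex.* Glue two copies of $\mathbb{CP}^2$ along $\mathbb{CP}^1$. Triangulate the result as a complex $\Delta$ on $[N]$ in which each copy contains a 4-simplex disjoint from $\mathbb{CP}^1$. Call these simplices $\tau_1$ and $\tau_2$.

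For $\varepsilon\in\{0,1\}^2$, obtain $\Delta^\varepsilon$ by deleting the open simplex $\tau_i$ whenever $\varepsilon_i=0$. Then
$$\Delta^{00}\simeq S^2,\qquad \Delta^{01}\simeq\Delta^{10}\simeq\mathbb{CP}^2,\qquad \Delta^{11}\simeq\mathbb{CP}^2\vee S^4.$$
The homology groups of these four spaces satisfy the relation in (b). Their ranks of $Sq^2$ are $0,1,1,1$.

*Step 2: the forms.* Put $r=N+1$ and use coordinates $x_0,\dots,x_N$. For $A\in\Delta$, including $A=\emptyset$, let $p_A$ be the point with $x_j=0$ for $j\in A$ and all other coordinates $1$. Write $p_i=p_{\tau_i}$. The convex hull of these points meets $\{x_j\le0\text{ for all }j\in A\}$ exactly when $A\in\Delta$.

Take the following forms.

1. The coordinates $x_1,\dots,x_N$.

2. Forms whose inequalities $f\le0$ define a polyhedral cone $C$ containing every $p_A$ in its interior. Choose $C$ so narrow that $x_0>0$ on $C\setminus0$, and that $C\setminus0$ misses $\{x_j\le0\text{ for all }j\in A\}$ whenever $A\notin\Delta$.

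3. For $i=1,2$, the $N-4$ forms $y-\lambda\sum_{j\in\tau_i}x_j$. Here $y$ runs through the forms $x_k-x_0$ for $k\in[N]\setminus\tau_i$, together with minus their sum. These forms vanish at $p_i$. Since $\tau_i$ is a maximal simplex, we can take $\lambda>0$ so large that they are negative at every other $p_A$.

4. Pairs $\pm l_1,\dots,\pm l_M$, where the $l_k$ are in general position and positive on $C\setminus0$. At each nonzero point, at least $M-r+1$ of these $2M$ forms are positive. Choose $M$ so large that $M-r+1>\max(m/3,4)$, where $m$ is the total number of forms.

Let $J_0$ index the forms $x_j$ and $+l_k$. Let $\Gamma_i$ index the $i$th group of forms of type 3, together with the five $x_j$ for $j\in\tau_i$.

The sets $\Gamma_1$ and $\Gamma_2$ are disjoint and have $r$ elements each. The forms in $\Gamma_i$ span the annihilator of $p_i$ and satisfy a relation with positive coefficients. Outside $\Gamma_i$, the forms in $J_0$ are positive at $p_i$ and the others are negative there.

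Perturb all the forms slightly, keeping those in $\Gamma_i$ zero at $p_i$, so that $\Gamma_1$ and $\Gamma_2$ are the only dependent $r$-sets. A generic choice works: in any other $r$-set, at most $r-1$ forms are confined to each of two distinct hyperplanes. The positive relations persist.

Finally, fix a much smaller $\delta>0$. For each $i$, subtract $\delta x_0$ from one chosen form in $\Gamma_i$ if $\varepsilon_i=1$, and add $\delta x_0$ to it if $\varepsilon_i=0$. The four resulting systems are in general position and define the complexes $K^\varepsilon$. By compactness, the conditions in items 2 and 4 survive these perturbations. This gives (a).

*Step 3: the subsets $J_0$ and $J_0^c$.* Let $A\subset J_0$. The set $J_0\setminus A$ is a non-face exactly when the forms in $A\cup J_0^c$ are all nonpositive at some nonzero point. We claim that this happens exactly when $A\in\Delta^\varepsilon$.

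By items 2 and 4, it requires $A\in\Delta$. If $A\in\Delta\setminus\{\tau_1,\tau_2\}$, a point near $p_A$ satisfies all the original inequalities strictly, so it still works after perturbation. If $A=\tau_i$ and $\varepsilon_i=1$, the point $p_i$ works. If $A=\tau_i$ and $\varepsilon_i=0$, a positive combination of the forms in $\Gamma_i$ equals $x_0$, so no point works. This proves the claim.

Thus $K^\varepsilon_{J_0}$ is the combinatorial Alexander dual of $\Delta^\varepsilon$ on the ground set $J_0$. In turn, $K^\varepsilon_{J_0^c}$ is Alexander dual to $K^\varepsilon_{J_0}$ in the sphere $K^\varepsilon$. The degree shifts are independent of $\varepsilon$. Duality preserves the rank of $Sq^2$, because $Sq^2$ is its own conjugate in the Steenrod algebra.

So (b) holds for $J_0$ and $J_0^c$. By Step 1, each of these two subsets contributes $-1$ to
$$\rho(K^{00})+\rho(K^{11})-\rho(K^{01})-\rho(K^{10}).\tag{10}$$

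*Step 4: all other subsets.* Put $G_i^+=J_0\setminus\Gamma_i$ and $G_i^-=J_0^c\setminus\Gamma_i$.

Whether an $(r+1)$-set satisfies a positive relation is independent of $\varepsilon$, unless the set has the form $\Gamma_i\cup\{j\}$. In that case, expand $f_j$ in the basis $\Gamma_i$. The coefficients of $f_j-f_j(p_i)x_0$ stay bounded as $\delta\to0$. Those of $x_0$ have order $1/\delta$, and they are all negative if $\varepsilon_i=1$ and all positive if $\varepsilon_i=0$. So a positive relation exists exactly when $j\in G_i^+$ and $\varepsilon_i=1$, or $j\in G_i^-$ and $\varepsilon_i=0$.

Changing $\varepsilon_i$ therefore exchanges the two balls $\partial G_i^+*G_i^-$ and $G_i^+*\partial G_i^-$, which have the same boundary, and changes nothing else.

If $J\setminus\Gamma_i$ is empty, then $K^\varepsilon_J$ is unchanged. If $J\setminus\Gamma_i$ is nonempty and is neither $G_i^+$ nor $G_i^-$, both balls restrict to contractible complexes on $J$. These are attached along the same subcomplex, so the homotopy type of $K^\varepsilon_J$ is unchanged.

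The sets $\Gamma_1$ and $\Gamma_2$ are disjoint and do not cover $[m]$. So the only subsets with $J\setminus\Gamma_i\in\{G_i^+,G_i^-\}$ for both $i$ are $J_0$ and $J_0^c$. For every other $J$, the homotopy type of $K^\varepsilon_J$ is independent of $\varepsilon_1$ or independent of $\varepsilon_2$. Such a $J$ satisfies (b) and contributes $0$ to (10).

Hence (10) equals $-2$, which proves (c). ∎

Now form connected sums along facets:
$$K=K^{00}\#K^{11},\qquad K'=K^{01}\#K^{10}.$$
These are again boundaries of simplicial $n$-polytopes [BP, §1.1]. Write either one as $L=L^1\#L^2$, and let $\phi$ be the deleted facet. For a vertex subset $J$ of $L$, let $L^i_J$ be the full subcomplex of $L^i$ on the vertices that lie in $J$.

**The bigraded groups agree.** The complexes $L^1_J$ and $L^2_J$ meet in a simplex or are disjoint. Their union differs from $L_J$ by at most one $(n-1)$-cell. So, with any coefficients, there is a natural isomorphism
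$$\widetilde H^d(L_J)\cong\widetilde H^d(L^1_J)\oplus\widetilde H^d(L^2_J)\qquad(1\le d\le n-3).\tag{11}$$
Each vertex subset $I$ of $L^i$ arises from $\binom{m-n}{j-|I|}$ sets $J$ of size $j$. By (b), the bigraded groups for $K$ and $K'$ agree in this range of $d$.

The group $\widetilde H^0(L_J)$ is $\mathbb Z$ if $J$ misses $\phi$ and meets both sides, and is zero otherwise. Alexander duality then determines $\widetilde H^{n-2}(L_J)$. The degrees $d=-1$ and $d=n-1$ contribute only the unit and the fundamental class. So all the bigraded groups agree.

**The rings agree.** We claim that a product of two homogeneous classes of positive degree in $H^*(\mathcal Z_L)$ vanishes unless it has top degree.

Suppose not. The product stays nonzero modulo some integer $q$. Poincaré duality over $\mathbb Z/q$ then gives three classes
$$y_k\in\widetilde H^{d_k}(L_{I_k};\mathbb Z/q),\qquad d_k\ge0,$$
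whose product is nonzero and has top degree. Thus $d_1+d_2+d_3=n-3$. Order the classes so that $d_3$ is largest. Then $1\le d_1+d_2+1\le n-3$.

By (11) and the naturality of the product, $y_1y_2$ gives a nonzero product of two classes of positive degree in $H^*(\mathcal Z_{L^i};\mathbb Z/q)$ for some $i$. This product lies below the top degree. Poincaré duality for $\mathcal Z_{L^i}$ now gives a nonzero triple product. Its factors are supported on three pairwise disjoint non-faces of $L^i$. This contradicts (a) and proves the claim.

The multiplication is therefore determined by the Poincaré pairing. This pairing kills torsion. Modulo torsion, it pairs the summand for $J$ perfectly with the summand for $J^c$, and trivially with all others. Choose dual bases for each pair $\{J,J^c\}$. This shows that the bigraded ring depends only on the bigraded groups. Hence $H^*(\mathcal Z_K)\cong H^*(\mathcal Z_{K'})$ as bigraded rings.

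**The ranks of $Sq^2$ differ.** By (a), each $L^i_J$ has zero reduced homology in degrees $0,1,2$. Alexander duality and (11) then give
$$\widetilde H^{n-4}(L_J;\mathbb F_2)=\widetilde H^{n-3}(L_J;\mathbb F_2)=0.$$
Also, $Sq^2$ vanishes in degree $0$. So every nonzero $Sq^2$ on $L_J$ has both its source and its target in the range of (11). It follows that
$$\rho(L)=2^{m-n}\bigl(\rho(L^1)+\rho(L^2)\bigr).$$
By (c), $\rho(K)\ne\rho(K')$. Thus $\mathcal Z_K$ and $\mathcal Z_{K'}$ are not stably homotopy equivalent. ∎
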